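\documentclass[a4paper]{llncs}
\usepackage{amsmath,amssymb,framed}
\newcommand{\Narrow}{\mathsf{Narrow}}
\newcommand{\Prod}{\mathsf{Prod}}
\newcommand{\Phase}{\mathsf{Phase}}
\newcommand{\Bin}{\mathsf{Bin}}
\newcommand{\Ser}{\mathcal{S}}
\newcommand{\fset}{\mathtt{set}}
\newcommand{\fget}{\mathtt{get}}
\newcommand{\head}{\mathsf{head}}
\newcommand{\bx}{\mathrm{box}}
\newcommand{\Safe}{\mathrm{Safe}}
\newcommand{\debt}{\mathrm{debt}}

\begin{document}
\title{Consensus from Historyless Objects in Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

We study how many historyless objects $n$ asynchronous processes need in order to solve obstruction-free consensus.
In 1993, Fich, Herlihy and Shavit proved a lower bound of $\Omega(\sqrt n)$, and they conjectured that the true bound is linear.
Linear lower bounds have since been proved for registers, for swap objects that cannot be read, and for historyless objects with domains of constant size.
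We show that no linear lower bound holds for historyless objects in general: $O(n\log\log\log n/\log\log n)$ readable swap objects suffice.
The best previous upper bound was $n-1$.

\section{Introduction}
A shared object is \emph{historyless} if its value is determined by the last updating operation applied to it.
Examples are read/write registers, test-and-set bits and swap objects.
The most general one is the \emph{readable swap object}, which can simulate any other \cite{EFR}.
These objects cannot solve wait-free consensus for three processes \cite{Herlihy}.
They can solve \emph{obstruction-free} consensus, in which a process has to decide only if it runs alone for long enough.
The number of objects needed for this task is a standard measure of the strength of a synchronization primitive \cite{FHS,EGSZ}.

Fich, Herlihy and Shavit \cite{FHS} proved that $n$ processes need $\Omega(\sqrt n)$ historyless objects, and conjectured a linear bound.
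For registers the conjecture is now a theorem \cite{Zhu,EGZ}.
For the whole class, it has remained open whether a linear number of objects is necessary \cite{EGSZ,Ovens}.

In this paper, we answer the question in the negative.
The obstacle to saving space is the \emph{pending write}: a process stalls just before a write and later destroys information that others rely on.
Our algorithm forces the scheduler to use up its pending writes.
It rests on three ideas.

First, processes announce their writes on a board of about $n/J$ swap objects, where $J$ grows slowly with $n$.
So small a board can lose information.
However, a process that erases information with a swap also learns it.
As a result, such losses cannot be nested $J$ deep.

Second, we represent a Boolean flag by the fact that certain registers have \emph{changed}.
An old pending write cannot clear such a flag.
It can only raise it falsely, and then the write is no longer pending.
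In a pool of $2n/J^2$ registers, half have at most $J^2$ pending writes.
If we recycle the registers of falsely raised flags $J^2$ times, we obtain flags that cannot be raised falsely.

Third, recycling needs a board that does not lose information for long.
Suppose that we have a series of attempts at agreement that can only be defeated by losses nested $j$ deep.
A loss that outlasts several such defeats gives a nesting of depth $j+1$.
Hence either recycling works or the depth increases.
After $J$ levels, each with its own pool, we have a series that cannot be defeated.

Our results are the following.
\begin{itemize}
\item We give a deterministic obstruction-free consensus algorithm, for arbitrary inputs, from $O(n\log\log\log n/\log\log n)$ readable swap objects (Theorem~\ref{thm:main}).
\item Consequently, in the space hierarchy of \cite{EGSZ}, read and swap together are asymptotically stronger than read and write, and than swap alone.
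\item The same bound holds for randomized wait-free consensus against an oblivious adversary (Corollary~\ref{cor:rand}).
\end{itemize}

\paragraph{Related Work}
Consensus can be solved with $n$ registers \cite{AH}.
Gelashvili \cite{Gel} proved a linear lower bound for anonymous processes, Zhu \cite{Zhu} proved that $n-1$ registers are needed in general, and Ellen, Gelashvili and Zhu \cite{EGZ} raised this to $n$.
These proofs reuse processes that have overwritten information.
They do not extend to swap, where such a process sees what it has overwritten.

The paper \cite{EGSZ} solves consensus with $n-1$ readable swap objects.
Ovens \cite{Ovens} shows that $n-1$ objects are necessary and sufficient if they support swap but not read.
He also shows that $(n-2)/(3b+1)$ readable swap objects are necessary if their domains have size $b$.
For unbounded domains, he lists $\Omega(\sqrt n)$ and $n-1$ as the best known bounds.
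Our algorithm uses reads, swaps and large domains, and by the results above it cannot do without any of them.
Sublinear space was known for the weaker problem of leader election \cite{GHHW}.

We use several known techniques.
Sweeping over swap objects, and counting the processes that learn a value by erasing it, comes from \cite{EGSZ,Ovens}.
In particular, our Lemma~\ref{lem:fork} iterates the argument of \cite[Lemma~5]{Ovens}.
Our rounds alternate an unreliable agreement procedure with commit-adopt \cite{Gafni}, as in \cite{Aspnes}.
Our set agreement procedure adopts the value of the highest round, as in Paxos \cite{Lamport}.
Collecting a set repeatedly until it is stable goes back to \cite{ABDPR}.

\section{Preliminaries}
There are $n$ processes, with identifiers $0,\dots,n-1$.
An execution is an arbitrary interleaving of their steps, each of which applies one operation to one shared object.
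A \emph{register} supports read and write.
A \emph{readable swap object} supports read and $\mathtt{swap}(x)$, which stores $x$ and returns the previous value.
Domains are unbounded.
A readable swap object can serve as a register, so we use both kinds and count them together.

\begin{framed}
\noindent\textbf{Obstruction-free consensus}

\noindent\textbf{Given:} An input value for each process.

\noindent\textbf{Required:} All decisions are equal, and equal to some input. From every reachable configuration, an undecided process that runs alone decides.
\end{framed}

The integer $J\ge2$ is a parameter that we choose in Section~\ref{sec:main}. We put
\[ z=\lfloor n/J\rfloor+1,\qquad t=J^2,\qquad k=\bigl(2J(4J+3)\bigr)^J .\]
Choices that the algorithm leaves open are made by fixed deterministic rules.
The lemmas refer to an arbitrary fixed finite execution.

\section{Scripts and Forks}
We describe the algorithm as one sequential program, the \emph{script}, which the processes execute together.
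Each process continues from the most advanced state that it has heard of.

\smallskip\noindent\textbf{Syntax}.
We regard all subroutines as inlined and all loops as unrolled.
Thus the script is a linearly ordered, infinite set of \emph{locations}, and different uses of a subroutine are different \emph{copies} of it.
Each location holds one instruction, which passes control to a later location.
The only exception is the last instruction, which decides.
An instruction may compute locally, inspect the set $K$ defined below, and either read several registers in turn or write one register.
A \emph{state} consists of a location and values for the variables of the script.
It \emph{targets} a register $o$ if its instruction is a write to $o$.

\smallskip\noindent\textbf{Semantics}.
The \emph{board} consists of readable swap objects $Z_1,\dots,Z_z$, which initially hold $\emptyset$.
Each process $p$ keeps a growing set $K$.
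Initially $K$ contains one state, at the first location, with the identifier and input of $p$.
The process repeats the following iteration.
\begin{enumerate}
\item Let $\sigma$ be a state in $K$ with the latest location. Add the \emph{ticket} $(p,i,\sigma)$ to $K$, where $i$ is the number of this iteration. Put $K_0:=K$.
\item For $h=1,\dots,z$: swap $K_0$ into $Z_h$ and add the elements of the response to $K$. Abandon the iteration as soon as $K\ne K_0$.
\item Read $Z_1,\dots,Z_z$. Abandon the iteration unless all reads return $K_0$.
\item Execute the instruction of $\sigma$. Add the resulting state, tagged with the ticket, to $K$.
\end{enumerate}
An iteration $X$ that passes line~3 is a \emph{post}, and $K_X$ denotes its set $K_0$.
The post \emph{occurs} at the time of its last swap and \emph{runs} $\sigma$.
Its location and its target, if any, are those of $\sigma$.
We distinguish carefully between occurring before and being located before.

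A state together with its ancestors forms a \emph{thread}.
The instructions of a thread are executed one after the other, possibly by different processes.
Threads may share prefixes.
A post $Y$ \emph{knows} a post $X$ if $K_Y$ contains the ticket of $X$.
Each post knows the earlier posts of its thread.

\begin{lemma}\label{lem:know}
When a post $X$ occurs, all board objects hold $K_X$.
If $Y\ne X$ knows $X$, then $K_X\subseteq K_Y$, $Y$ occurs after $X$, and $Y$ is not located before $X$.
In particular, knowing is transitive.
\end{lemma}
\begin{proof}
Since tickets are fresh, $K_X$ is swapped into each $Z_h$ only once.
It stays there until it is read in line~3, which gives the first claim.
Every set that contains the ticket of $X$ includes $K_X$, and hence the state that $X$ runs.
By line~1, $Y$ is then not located before $X$.
Finally, $Y$ starts after the first swap of $X$, and $Z_1$ does not change from that swap until $X$ occurs.
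So all swaps of $Y$ come later.\qed
\end{proof}

\noindent\textbf{Forks}.
A post need not know all earlier posts.
We measure this loss of information as follows.
A \emph{$j$-fork} is a sequence of posts $X_1,Y_1,\dots,X_j,Y_j$, in strictly increasing order of time, such that no $Y_b$ knows any $X_a$.
A \emph{$j$-block from $U$ to $V$} consists of a post $U$, a later post $V$, and a $j$-fork strictly between them.
The empty sequence is a $0$-fork.

\begin{lemma}\label{lem:fork}
There is no $J$-fork.
\end{lemma}
\begin{proof}
Given a $j$-fork, call a set marked if it contains the ticket of some $X_a$.
At $X_a$ all board objects hold marked sets, and at $Y_a$ none does.
In between, each object undergoes a swap that stores an unmarked set and returns a marked one.
A process that performs such a swap stores only marked sets afterwards.
So these $jz$ swaps are by distinct processes, and $jz\le n<Jz$.\qed
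\end{proof}

The next lemma turns forks into a means of synchronization.

\begin{lemma}\label{lem:sync}
Let $j<J$, and let $A$ and $B$ be posts in a time interval that contains no $(j+1)$-fork.
If $2J$ successive $j$-blocks, disjoint in time, occur after $A$ and before $B$, then $B$ knows $A$.
\end{lemma}
\begin{proof}
Call a post black if it knows $A$, and white otherwise.
A white post knows no black post.
Suppose that $B$ is white.
If some block $U,X_1,\dots,Y_j,V$ is entirely white, then $A,U,X_1,\dots,Y_j$ is a $(j+1)$-fork.
If it is entirely black, then $X_1,\dots,Y_j,V,B$ is one.
Otherwise every block has both colours.
We then get a $(j+1)$-fork by taking black and white posts alternately from the first $2j+2$ blocks.\qed
\end{proof}

As a first application, the board alone can reduce any number of values to at most $k$.
An \emph{output} of a copy of a subroutine is the result held by a state at its exit.
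A post $X$ \emph{sees} the output if such a state is in $K_X$.
The following lemma is proved in Appendix~\ref{app:narrow}.

\begin{lemma}\label{lem:narrow}
There is a subroutine $\Narrow(v)$, which uses no registers, such that every output of a copy is the input of some thread to that copy, and no post sees more than $k$ different outputs of a copy.
\end{lemma}

\section{Calls, Rounds and Series}
\noindent\textbf{Calls}.
A \emph{call} is a fragment of the script that takes a bit and returns a bit.
It should be thought of as an attempt at binary consensus.
Its entry and its exit are two instructions that do nothing.
The \emph{idle call} has no other instructions and returns its input.
A call \emph{is entered} at the first post at its entry.
It \emph{fails} at a post at its exit with output $w$ if no earlier post at its entry had input $w$, or if an earlier post at its exit had output $1-w$.

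\smallskip\noindent\textbf{Rounds}.
To \emph{guard} a call $C$ is to surround it with the following code, called a \emph{round}.
Each round has its own six flags $\mathit{in}_0,\mathit{in}_1,a_0,a_1,b_0,b_1$.
\begin{quote}
$\fset(\mathit{in}_v)$; \ $w:=C(v)$; \ \textbf{if} $\fget(\mathit{in}_w)$ \textbf{then} $v:=w$;\\
$\fset(a_v)$;\\
\textbf{if} $\fget(a_{1-v})$ \textbf{then} \{\,\textbf{if} $\fget(b_{1-v})$ \textbf{then} $v:=1-v$\,\}\\
\textbf{else} \{\,$\fset(b_v)$; \textbf{if not} $\fget(a_{1-v})$ \textbf{then commit}\,\}
\end{quote}
A \emph{compound call} stores its input in a variable $v$ of its own.
Its body is a sequence of rounds, separated by instructions that do not change $v$.
A commit jumps to the exit of the compound call, with output $v$.

In our implementations of flags, $\fget$ is one instruction, while $\fset$ may take several.
Suppose that a $\fget(f)$ returns true, although no post in any $\fset(f)$ has occurred by the time it finishes.
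A post that runs the resulting state is a \emph{false alarm}.
A flag $f$ \emph{works before time $\tau$} if, before $\tau$,
\begin{description}
\item[(F1)] every $\fget(f)$ that starts after some $\fset(f)$ has finished returns true, and
\item[(F2)] there is no false alarm for $f$.
\end{description}

\begin{lemma}\label{lem:round}
Consider a compound call and the posts that occur before $\tau$.
\begin{enumerate}
\item[(a)] Suppose that the flags of the round guarding $C$ work before $\tau$. Then a post located in the body after this round occurs only after $C$ has failed.
\item[(b)] Suppose that the flags of all its rounds work before $\tau$, and that the exit is reached only by commits. Then the compound call does not fail before $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
We consider only the threads of posts before $\tau$.
By (F2), if a $\fget(f)$ in such a thread returns true, then some post in $\fset(f)$ has occurred.

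(a) Let $B$ be such a post, and suppose that $C$ has not failed before $B$.
All threads that left $C$ before $B$ have the same output $w$.
Some thread finished $\fset(\mathit{in}_w)$ before the first of them left.
By (F1) they all continue with $v=w$, so no post in $\fset(a_{1-w})$ precedes $B$.
Hence the thread of $B$ committed in this round, a contradiction.

(b) A thread changes $v$ to $u$ only if an earlier post in the same round had $v=u$.
By induction, every output was the input at an earlier post at the entry.
Now take the first round in which some thread commits, say with value $u$.
That thread finished $\fset(a_u)$ and $\fset(b_u)$, and then started a $\fget(a_{1-u})$ that returned false.
By (F1), a thread that finishes $\fset(a_{1-u})$ does so after this start.
It therefore finds $a_u$ and $b_u$ true and switches to $u$.
In particular, no thread starts $\fset(b_{1-u})$, so threads with value $u$ keep it.
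Thus all threads leave the round with $v=u$, and $v$ never changes again.\qed
\end{proof}

\noindent\textbf{Series}.
A \emph{series} is a fragment with finitely many distinguished calls, which it executes in a fixed order.
We refer to these simply as its calls.
In the final script each of them is guarded by exactly one round, and these rounds do not count as the series' own code.
A thread can enter a series only at the beginning, but may leave it early by a commit.

A series is \emph{exhausted} if its last call is entered, and each call after the first is entered only after the preceding one has failed.
The time of exhaustion is the time at which the last call is entered.
Consecutive calls of an exhausted series again form an exhausted series.
The core of the paper is the following statement.
We prove it under a lower bound on $n$ in terms of $J$, which is given in Section~\ref{sec:construct}.

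\begin{proposition}\label{prop:series}
Let $P_1,\dots,P_J$ be disjoint pools of $2\lceil n/t\rceil$ registers each.
For $0\le j\le J$ there is a series $\Ser_j$, whose own code uses only the registers in $P_1,\dots,P_j$, with the following property.
If a copy of $\Ser_j$ is exhausted, then there is a $j$-block from the post that enters its first call to the post that enters its last call.
\end{proposition}

It is understood that the rounds guarding the calls of $\Ser_j$ do not write to $P_1,\dots,P_j$.
This will hold for every copy in our script.
Different copies of $\Ser_j$ share the same pools.
We write $R_j$ for the number of calls of $\Ser_j$.

\section{Recycling Registers}
The series $\Ser_0$ consists of two idle calls, and clearly satisfies the proposition.
For the rest of this section, we fix $j<J$, assume the proposition for $\Ser_j$, and put $P=P_{j+1}$.

\subsection{Constructing $\Ser_{j+1}$}\label{sec:construct}
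A \emph{wait} is the series made of $4J+1$ consecutive copies of $\Ser_j$.
We use the numbers
\begin{gather*}
W=(4J+1)R_j,\qquad N=(t+2)(3k+2)W,\qquad \Lambda=6\cdot2^kN,\\
Q=2\Lambda^{t+3},\qquad s_\ell=\lfloor n/\Lambda^{t+3}\rfloor\cdot\Lambda^{t+1-\ell}\quad(0\le\ell\le t+1).
\end{gather*}
We assume $n\ge\Lambda^{t+3}$. Then $s_{t+1}\ge1$ and $Qs_{t+1}>n$.

\smallskip\noindent\textbf{Batches}.
A post that writes to a pool register writes its ticket.
Hence a pool register never returns to an earlier value.
A \emph{batch} $(M,x)$ is a set $M\subseteq P$ together with a value $x(o)$ that has been read from each $o\in M$.
It is \emph{worn} if no $o\in M$ holds $x(o)$ any longer.
A worn batch stays worn.
An instruction tests for this by reading the registers of $M$.
In set-theoretic statements we identify a batch with $M$.

\smallskip\noindent\textbf{Producers}.
For $0\le\ell\le t+1$ we define a series $\Prod_\ell(F)$, called a \emph{producer}.
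The parameter $F\subseteq P$ lists registers that are in use elsewhere, and it may differ between threads.
A producer ends with a wait, followed by a \emph{collect} instruction that returns a batch of size $s_\ell$.
The aim is that each register of this batch has at most $t-\ell$ pending writes.

The producer $\Prod_0(F)$ consists of just the wait and the collect instruction.
The \emph{load} of a register $o$ is the number of processes whose last ticket in $K$ carries a state that targets $o$.
The collect instruction picks $s_0$ registers of $P\setminus F$ with load at most $t$, reads them, and returns this batch.

\smallskip\noindent\textbf{Phases}.
The producer $\Prod_{\ell+1}(F)$ works in phases $e=0,1,2,\dots$, each of which prepares the flags for the next.
The series $\Phase_e$ is as follows.
The sets $H_e$ and the words ``watch'' and ``spent'' are defined right after it.
\begin{enumerate}
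\item $\beta:=\Prod_\ell(F\cup H_{e-1}\cup H_e)$.
\item Choose a \emph{spare} batch $\gamma$. If the thread watches a spare in phase $e$, take one. Otherwise, if a mailbox that it watched in phase $e-1$ is spent, take one. Otherwise there is no spare, and $\gamma=\bot$.
\item Run $\Narrow((\beta,\gamma))$. The outputs of this copy are called \emph{plans}.
\item Let $T_0$ be the set of plans seen. For $i=1,\dots,3k$, run a wait and then let $T_i$ be the set of plans seen.
\end{enumerate}
The calls of $\Phase_e$ are those of its producer and of the waits in step~4.
We call $T_0\subseteq\dots\subseteq T_{3k}$ the thread's \emph{chain for phase $e+1$}.
By Lemma~\ref{lem:narrow} these sets have between $1$ and $k$ elements, so some set occurs at least four times.
The first such set is the thread's \emph{home set}.
A set that occurs at least twice is \emph{stable}.
We let $H_{e+1}$ consist of all registers in the plans of $T_{3k}$, and put $H_{-1}=H_0=\emptyset$.

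\smallskip\noindent\textbf{Mailboxes}.
For each nonempty set $T$ of at most $k$ plans we define a batch $\bx(T)$, by induction on $|T|$.
Take the batch $\beta$ of the least plan in $T$, in some fixed order.
Restrict it to its first $s_\ell/2^k$ registers that lie in no $\bx(T')$ with $\emptyset\ne T'\subsetneq T$.
There are enough registers, since there are fewer than $2^k$ such $T'$.
We cut $\bx(T)$ into $6N$ batches of size $s_{\ell+1}$, called \emph{mailboxes}.
A phase will have at most $N$ rounds, so each of its flags $f$ gets a mailbox $\bx(T,f)$ of its own.

In phase $e\ge1$, a thread implements flags using its chain for phase $e$.
\begin{itemize}
\item $\fget(f)$ tests whether $\bx(T,f)$ is worn, where $T$ is the home set.
\item $\fset(f)$ goes through all stable sets $T$ and all registers $o$ of $\bx(T,f)=(M,x)$. It reads $o$ and, \emph{only if} the value is $x(o)$, writes to $o$ in the next instruction.
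\end{itemize}
In phase $e\ge1$ the thread \emph{watches} the mailboxes of its stable sets and the spares of the plans in these sets.
Nothing is watched before phase~$1$.
Phase $e\ge1$ begins at a location $\head_e$.
An instruction finds a batch watched in phase $e$ \emph{spent} if it finds it worn and no state in $K$ located at or after $\head_e$ targets it.

\smallskip\noindent\textbf{Assembling the parts}.
The producer $\Prod_{\ell+1}(F)$ is the following series.
\begin{enumerate}
\item $\Phase_0$.
\item The \emph{long call}, a compound call that does the following for $e=1,2,\dots$
 \begin{itemize}
 \item At $\head_e$: if a plan in the home set has a spare, jump to the exit with output $v$.
 \item Run $\Phase_e$, with each of its calls guarded using the flags of phase $e$.
 \end{itemize}
\item A wait.
\item Collect: consider the batches watched by the states in $K$ at the locations $\head_e$ of this copy. Take a spent one with the least $e$, and return its registers with the values just read. If there is none, read and return any $s_{\ell+1}$ registers of $P\setminus F$.
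\end{enumerate}
Its calls are those of $\Phase_0$, the long call, and those of the final wait.
The calls inside the long call are already guarded and are not counted.

Finally, $\Ser_{j+1}$ consists of an idle call, a wait, $Q$ copies of $\Prod_{t+1}(\emptyset)$, another wait, and another idle call.

We check that the construction is well defined.
The producer $\Prod_0$ has $W$ calls, and $\Prod_{\ell+1}$ has $(3k+1)W+1$ more calls than $\Prod_\ell$.
So every producer and every phase has at most $N$ calls.
Each nesting of producers adds at most $4ks_0$ registers to $F$. Hence
\[ |F|+s_0\le(4k(t+1)+1)s_0\le\Lambda s_0\le n/\Lambda\le n/t .\]
At most $n/t$ registers have load above $t$, so a collect instruction always finds enough registers.

\subsection{Correctness of $\Ser_{j+1}$}
Let $\Ser$ be an exhausted copy of $\Ser_{j+1}$, and let $U$ and $V$ be the posts that enter its first and last call.
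Assume, for a contradiction, that there is no $(j+1)$-fork strictly between $U$ and $V$.
\emph{In this subsection we consider only events before $V$.}
Posts located in $\Ser$, other than $U$, occur after $U$.

We first show that an exhausted wait acts as a barrier.

\begin{lemma}\label{lem:barrier}
Let a wait inside $\Ser$ be exhausted at time $\tau$.
Let $A$ be a post after $U$ that is located before the wait, or that occurs before the wait is entered.
Then $A$ occurs before $\tau$, and every post after $\tau$ knows $A$.
\end{lemma}
\begin{proof}
The proposition for $\Ser_j$ gives $4J+1$ successive $j$-blocks.
The first starts with the post $E$ that enters the wait, and the last ends at $\tau$.
By Lemma~\ref{lem:sync}, a post after block $2J+1$ knows $E$, so it is not located before the wait.
In both cases, therefore, $A$ precedes the last $2J$ blocks.
Apply Lemma~\ref{lem:sync} again.\qed
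\end{proof}

\noindent\textbf{Debts}.
A write to $P$ is \emph{internal} if its post is located in $\Ser$, and \emph{foreign} otherwise.
Foreign writes stem from other copies of $\Ser_{j+1}$, and their announcements may have been lost.
Fix one of the $Q$ outermost producers of $\Ser$, and let $\theta$ be the time at which its first call is entered.
For a location $\pi$, a register $o\in P$ and a time $\tau\ge\theta$, let
\begin{align*}
\debt_\pi(o,\tau)={}&\#\{\text{posts located in $\Ser$ before $\pi$ that target $o$}\}\\
&-\#\{\text{internal writes to $o$ up to time $\tau$}\}\\
&-\#\{\text{foreign writes to $o$ between $\theta$ and $\tau$}\}.
\end{align*}
The first term does not depend on $\tau$, so every write to $o$ lowers the debt by one.
A batch $(M,x)$ is \emph{$c$-light at $\pi$} if, for each $o\in M$, we have $\debt_\pi(o,\tau)\le c$ at the time $\tau$ at which $x(o)$ was read.
The following two facts are immediate.
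\begin{description}
\item[(D1)] If a batch is $c$-light at $\pi$, and no post located in $[\pi,\pi')$ targets it, then it is $c$-light at $\pi'$.
\item[(D2)] If a batch is $c$-light at $\pi$ and a test finds it worn, then its registers with the values read by the test are $(c-1)$-light at $\pi$.
\end{description}

For a copy $\Pi$ of a producer, let $\Safe(\Pi)$ be the set of registers that belong to the parameter $F$ in every thread that enters $\Pi$.
Each register in a batch arising within $\Pi$ was originally picked outside a superset of some thread's $F$. Therefore:
\begin{description}
\item[(S)] All batches collected or watched within $\Pi$ are disjoint from $\Safe(\Pi)$, and no state in the own code of $\Pi$ targets $\Safe(\Pi)$.
\end{description}
We call $\Pi$ \emph{shielded} if no state in the guarding code around its calls targets $P\setminus\Safe(\Pi)$.

\begin{lemma}\label{lem:prod}
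Let $\Pi$ be a copy of $\Prod_\ell$ within the fixed outermost producer, or that producer itself.
If $\Pi$ is exhausted and shielded, then every batch that it returns is $(t-\ell)$-light at its collect location.
\end{lemma}
\begin{proof}
We use induction on $\ell$.
Note that the own code of a wait does not write to $P$.

Let $\ell=0$, let $B$ be a post at the collect location $\pi$, and let $o$ be a register that it picks.
Then $o\notin\Safe(\Pi)$.
Since $\Pi$ is shielded, all posts counted in the first term of $\debt_\pi(o,\cdot)$ are located before the wait.
By Lemma~\ref{lem:barrier}, $B$ knows them.
If one of them has not performed its write when $B$ occurs, then its ticket is the last ticket of its process.
The number of such posts is thus at most the load of $o$, which is at most $t$.

Now assume the lemma for $\ell$, put $c=t-\ell$, and let $\Pi$ be an exhausted and shielded copy of $\Prod_{\ell+1}$.
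Let $\Pi_e$ be the producer in step~1 of its phase $e$.
Let $D_e$ be the union of all batches watched in phase $e$, taken over all chains for that phase.
Call phase $e\ge1$ \emph{ready} if $\Phase_0,\dots,\Phase_{e-1}$ are exhausted.
Phase~$1$ is ready because $\Pi$ is exhausted.
Steps 1--3 below describe ready phases.
Step~4 finds a spent batch, and Step~5 concludes.

\smallskip\noindent\emph{Step 1. If phase $e$ is ready, then (i) every home set is stable in every chain, (ii) distinct mailboxes watched in phase $e$ are disjoint, and (iii) $D_e\subseteq\Safe(\Pi_e)\cap\Safe(\Pi_{e+1})$.}

Let $(T_i)$ and $(T'_i)$ be two chains for phase $e$.
By Lemma~\ref{lem:barrier}, the post that computes $T'_{i+1}$ knows the post that computes $T_i$.
So $T_i\subseteq T'_{i+1}$, and symmetrically $T'_i\subseteq T_{i+1}$.
If $T_i=T_{i+3}$, then $T_i\subseteq T'_{i+1}\subseteq T'_{i+2}\subseteq T_{i+3}$ are all equal, which gives (i).
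If $T_i=T_{i+1}$ and $T'_h=T'_{h+1}$ with $i\le h$, then $T_i\subseteq T'_{h+1}$.
So stable sets are comparable, and (ii) follows from the definition of $\bx$.
Every stable set is also contained in $T'_{3k}$.
Hence $D_e\subseteq H_e$ in every thread, which gives (iii).

A finished $\fset(f)$ leaves $\bx(T,f)$ worn for each of its stable sets $T$.
By (i), the flags of a ready phase therefore satisfy (F1).

\smallskip\noindent\emph{Step 2. If phase $e$ is ready, then a state in phase $e$ or $e+1$ that targets $D_e$ belongs to a $\fset$ operation on a flag of phase $e$. It does not target a spare watched in phase $e$.}

By (S) and (iii), the own code of $\Pi_e$ and $\Pi_{e+1}$ does not target $D_e$.
The mailboxes of phase $e+1$ are cut from batches returned by $\Pi_e$, so they are disjoint from $D_e$ as well.
This proves the first claim.
A spare watched in phase $e$ was chosen in phase $e-1$, so it lies in $D_{e-1}\cup D_{e-2}\subseteq\Safe(\Pi_{e-1})$.
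By (S), the mailboxes of phase $e$ are disjoint from this set.

\smallskip\noindent\emph{Step 3. If phase $e$ is ready, then every batch watched in phase $e$ is $c$-light at $\head_e$.}

We use induction on $e$ and begin with mailboxes.
Consider the guarding code around the calls of $\Pi_{e-1}$, and all code between the collect location of $\Pi_{e-1}$ and $\head_e$.
Within $P$, this code targets only $\Safe(\Pi_{e-1})$.
For $e=1$ this holds because $\Pi$ is shielded and $\Safe(\Pi)\subseteq\Safe(\Pi_0)$.
For $e>1$ it holds by (iii).
So $\Pi_{e-1}$ is shielded, and it is exhausted since phase $e$ is ready.
By the lemma for $\ell$, together with (S) and (D1), its batches are $c$-light at $\head_e$.
The mailboxes are parts of these batches.

A spare watched in phase $e$ has one of two origins.
If it was a spare watched in phase $e-1$, then it is $c$-light at $\head_{e-1}$, and Step~2 and (D1) apply.
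Otherwise it is a mailbox of phase $e-2$, and hence $c$-light at $\head_{e-2}$.
It was found spent by a post that follows the final wait of $\Pi_{e-1}$.
By Lemma~\ref{lem:barrier} this post knows all posts located in phase $e-2$, so none of those targets the batch.
By Step~2, no post in phase $e-1$ does either.
Again (D1) applies.

\smallskip\noindent\emph{Step 4. There are a ready phase $e$, a post at $\head_e$, and a batch $\mu$ watched by its state, such that $\mu$ is worn when the final wait of $\Pi$ is exhausted, and no state located between $\head_e$ and the collect location of $\Pi$ targets $\mu$.}

By shielding and (S), states after the long call do not target any watched batch.
So we only have to consider states inside the long call.

Let $\tau$ be the time of the first false alarm for a flag of the long call, or the time of $V$ if there is none.
The flags of a ready phase work before $\tau$.
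By Lemma~\ref{lem:round}(a) and induction on $e$, we obtain:
\begin{itemize}
\item[$(*)$] If the last call of $\Phase_e$ or of $\Pi_e$ is entered before $\tau$, then that series is exhausted. Every phase for which a chain is computed before $\tau$ is ready.
\end{itemize}

\emph{Case 1: there is a false alarm at $\tau$}, say for the flag $f$ of phase $e$.
This phase is ready by $(*)$.
Let $\mu$ be the mailbox that was tested, and take the post at $\head_e$ in the same thread.
The mailbox was worn before any post in $\fset(f)$ occurred.
Hence every $\fset(f)$ skips all writes to $\mu$.
By (ii) and Step~2, no state in phase $e$ or $e+1$ targets $\mu$.

The last call of $\Pi_{e+1}$ is not entered before $\tau$.
Otherwise its final wait would be exhausted before $\tau$ by $(*)$, and the false alarm, which is located before that wait, would contradict Lemma~\ref{lem:barrier}.
So every thread that chooses a spare in phase $e+1$ does so after $\tau$.
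By (i) it watched $\mu$ in phase $e$, and $\mu$ is spent for it.
Thus all plans made in phase $e+1$ have spares, whether or not that phase is ready.
No thread therefore continues in the loop beyond $\head_{e+2}$, and no later state targets $\mu$.
Finally, $\mu$ is worn at $\tau$.
By Lemma~\ref{lem:barrier}, this is before the final wait of $\Pi$ is exhausted.

\emph{Case 2: there is no false alarm.}
By $(*)$, all phases that are reached are ready, so their flags work.
Since $\Pi$ is exhausted, the long call fails.
By Lemma~\ref{lem:round}(b), some thread jumps to the exit from a location $\head_{e_0}$.
Its home set contains a plan with a spare.
By (i), every thread in phase $e_0$ watches a spare, so all plans made in that phase have spares.
Inductively, every thread in every later phase watches a spare.

Let $e$ be the last phase with a post at $\head_e$, and let $\mu$ be a spare watched by the state of such a post.
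By Step~2 and the choice of $e$, no state of the long call from $\head_e$ on targets $\mu$.
The batch was worn when it first became a spare.
This was before the post at $\head_e$, and hence, by Lemma~\ref{lem:barrier}, before the final wait of $\Pi$ is exhausted.

\smallskip\noindent\emph{Step 5.}
Let $B$ be a post at the collect location $\pi$ of $\Pi$.
By Lemma~\ref{lem:barrier}, it knows the post of Step~4, and it finds $\mu$ spent.
So it takes a spent batch $\mu'$ watched in some phase $e'\le e$.
This phase is ready, so $\mu'$ is $c$-light at $\head_{e'}$ by Step~3.
No post located in $[\head_{e'},\pi)$ targets $\mu'$.
For posts located before the final wait, this holds because $B$ knows them and finds $\mu'$ spent.
For the others it holds by shielding and (S).
By (D1) and (D2), the returned batch is $(c-1)$-light at $\pi$.\qed
\end{proof}

It remains to count the foreign writes.

\begin{proof}[of Proposition~\ref{prop:series}]
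For $1\le i\le Q$, let $\theta_i$ be the time at which the first call of the $i$-th outermost producer is entered.
Let $\theta_{Q+1}$ be the time at which the last wait of $\Ser$ is entered.
These producers are exhausted.
They are shielded, because the rounds guarding the calls of $\Ser$ do not write to $P$.

The thread of the post at $\theta_{i+1}$ has obtained a batch from the $i$-th producer.
By Lemma~\ref{lem:prod} with $\theta=\theta_i$, this batch is $(-1)$-light at the collect location.
Every internal write before $\theta_{i+1}$ has its post located before that location.
So the first two terms of the debt have a nonnegative sum.
Each of the $s_{t+1}$ registers of the batch has therefore received a foreign write between $\theta_i$ and $\theta_{i+1}$.
In total, at least $Qs_{t+1}>n$ foreign writes take place between $\theta_1$ and $\theta_{Q+1}$.

However, no post located outside $\Ser$ occurs in this period.
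For posts located before $\Ser$, this is Lemma~\ref{lem:barrier} for the first wait.
A post located after $\Ser$ would, by Lemma~\ref{lem:barrier} for the last wait, be known to the post at which the last call of that wait fails.
The latter is located in $\Ser$, contradicting Lemma~\ref{lem:know}.
Thus each of these foreign writes belongs to a post that occurred before $\theta_1$ and had not yet written at $\theta_1$.
Each process has at most one such post, so there are at most $n$ of these writes.

This contradiction shows that there is a $(j+1)$-fork strictly between $U$ and $V$, and hence a $(j+1)$-block from $U$ to $V$.\qed
\end{proof}

\section{The Consensus Algorithm}\label{sec:main}
\begin{theorem}\label{thm:main}
Obstruction-free consensus among $n$ processes, with arbitrary inputs, can be solved deterministically with $O(n\log\log\log n/\log\log n)$ readable swap objects.
The number of steps that a process needs when it runs alone is bounded by a function of $n$.
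\end{theorem}
\begin{proof}
Let $\Bin$ be the compound call whose body is $\Ser_J$ with every call guarded.
Each flag of these rounds is a separate register outside the pools, initially $0$.
Here $\fset$ writes $1$ and $\fget$ reads the register, so these flags always work.
If the last call of $\Ser_J$ were entered, then $\Ser_J$ would be exhausted by Lemma~\ref{lem:round}(a).
Proposition~\ref{prop:series} would then give a $J$-fork, contradicting Lemma~\ref{lem:fork}.
So threads leave $\Bin$ only by commits.
By Lemma~\ref{lem:round}(b), $\Bin$ never fails.

For arbitrary inputs we use the usual bitwise reduction (see \cite[Lemma~5.2]{EGSZ}).
The script keeps a pair $y$, initially the identifier and input in the initial state.
For $i=1,\dots,L=\lceil\log_2n\rceil$, it takes the $i$-th bit $b$ of the identifier in $y$ and executes
\[ \text{write $y$ to $G_{i,b}$};\qquad b:=\Bin(b);\qquad y:=\text{read }G_{i,b}. \]
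Then it decides the input in $y$.
The $G_{i,b}$ are additional registers.
The $L$ copies of $\Bin$ have separate flag registers, but share the board and the pools.
All threads leave the $i$-th copy with the same bit $b$, and $G_{i,b}$ has been written by then.
By induction, all pairs held after stage $i$ are initial pairs whose identifiers agree on the first $i$ bits.
Hence all decisions equal the input of one process.
Termination and the bound on solo steps are proved in Appendix~\ref{app:solo}.

It remains to choose $J$.
Put $g=6\cdot2^k(t+2)(3k+2)(4J+1)$ and $\Lambda_j=gR_j$.
Then $\Lambda_j$ is the number $\Lambda$ used in the construction of $\Ser_{j+1}$.
We have $R_0=2$ and $R_{j+1}\le2+2W+QN\le\Lambda_j^{t+4}$, so $\Lambda_{j+1}\le\Lambda_j^{t+5}$.
Therefore $R_J$ and all $\Lambda_j^{t+3}$ with $j<J$ are at most
\[ \Gamma=(2g)^{(t+5)^J}. \]
Since $t=J^2$ and $k=J^{O(J)}$, we have $\log\log\Gamma=O(J\log J)$.
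Take the largest $J$ with $\Gamma\le\sqrt n$.
Then $J=\Omega(\log\log n/\log\log\log n)$, and the assumption $n\ge\Lambda^{t+3}$ holds at every level.
For the finitely many $n$ that admit no such $J\ge2$, use the algorithm of \cite{EGSZ}.
The number of objects is
\[ z+2J\lceil n/J^2\rceil+L(6R_J+2)\le 3n/J+O(\sqrt n\log n), \]
which gives the stated bound.\qed
\end{proof}

Giakkoupis, Helmi, Higham and Woelfel \cite{GHHW} transform any deterministic obstruction-free algorithm whose solo runs take at most $b$ steps into a randomized wait-free algorithm against an oblivious adversary.
The new algorithm uses the same objects, and its expected step complexity is polynomial in $n$ and $b$.
This gives the following.

\begin{corollary}\label{cor:rand}
Randomized wait-free consensus against an oblivious adversary can be solved with $O(n\log\log\log n/\log\log n)$ readable swap objects.
\end{corollary}

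\section{Conclusions and Future Work}
We have shown that the space complexity of obstruction-free consensus from historyless objects is $o(n)$.
The linear lower bound for registers therefore does not extend to the class of objects studied by Fich, Herlihy and Shavit.
The result is asymptotic: the saving appears only for very large $n$, and the objects hold large values.

The exact complexity, between $\Omega(\sqrt n)$ and our bound, is not determined here.
In our construction the bottleneck is that each level raises the number of calls to a power of order $J^2$.
It also remains open whether sublinear space suffices for randomized wait-free consensus against an adaptive adversary.

\appendix
\section{Proof of Lemma~\ref{lem:narrow}}\label{app:narrow}
Let $k_j=(2J(4J+3))^j$.
We define subroutines $\Narrow_j$ for $0\le j\le J$, and put $\Narrow=\Narrow_J$.
Each has an entry and an exit instruction that do nothing.
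The subroutine $\Narrow_0(v)$ returns $v$.
The subroutine $\Narrow_{j+1}(v)$ executes the following \emph{stages} $r=1,2,\dots$
\begin{enumerate}
\item $u:=\Narrow_j(v)$.
\item At location $\mathsf{test}_r$: if the post sees at most $k_j$ outputs of the copy in step~1, go to $\mathsf{ok}_r$. Otherwise go to stage $r+1$. In the latter case, if $K$ contains a state at some $\mathsf{ok}_{r'}$, first set $v$ to the value $u$ of such a state with the largest $r'$.
\item At location $\mathsf{ok}_r$: jump to the exit with output $u$.
\end{enumerate}
Values are only copied within one copy of the subroutine, so every output is an input.
By Lemma~\ref{lem:fork}, it suffices to prove the following claim for $j=J$.

\begin{quote}
\emph{If a post $V$ sees more than $k_j$ outputs of a copy of $\Narrow_j$, then there is a $j$-block from the first post $U$ in that copy to $V$.}
\end{quote}

For $j=0$ this only says that $U$ precedes $V$, which is clear.
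Assume the claim for some $j<J$, and consider a copy of $\Narrow_{j+1}$.
Suppose that there is no $(j+1)$-fork strictly between $U$ and $V$.
We show that $V$ sees at most $k_{j+1}$ outputs.
Only posts before $V$ matter.

\smallskip\noindent\textbf{One stage}.
The states at $\mathsf{ok}_r$ carry fewer than $2Jk_j$ values.
To see this, choose for each value a post at $\mathsf{test}_r$ that creates such a state.
Each chosen post sees its own value as an output of $\Narrow_j$, and sees at most $k_j$ outputs in all.
Select the latest chosen post, discard all chosen posts whose values it sees, and repeat.
No selected post knows an earlier selected post, since it would then see its value.
So $2J$ selected posts would form a $J$-fork, and the bound follows.

\smallskip\noindent\textbf{All stages}.
Let $U_r$ be the first post in stage $r$, and let $V_r$ be the first post at $\mathsf{test}_r$ that sees more than $k_j$ outputs.
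If stage $r+1$ is reached, then $V_r$ exists and precedes all posts in that stage.
By induction there is then a $j$-block from $U_r$ to $V_r$, which we call block $r$.

Let $r$ be least such that some post $A$ occurs at $\mathsf{ok}_r$.
If there is none, $V$ sees no output.
Let $B$ be a post at $\mathsf{test}_{r'}$ with $r'\ge r+4J+2$.
The post $A$ is located before $U_{r+1}$, so it does not know $U_{r+1}$.
By Lemma~\ref{lem:sync} for blocks $r+2,\dots,r+2J+1$, it does not occur after block $r+2J+1$.
Hence blocks $r+2J+2,\dots,r+4J+1$ lie between $A$ and $B$, and $B$ knows $A$.
If $B$ moves to the next stage, it therefore adopts the value of a state at some $\mathsf{ok}_h$ with $r\le h<r'$.

By induction on the stage, every state at $\mathsf{ok}_h$ with $h\ge r$ carries a value that occurs at one of $\mathsf{ok}_r,\dots,\mathsf{ok}_{r+4J+2}$.
By the choice of $r$, every output seen by $V$ is such a value.
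There are at most $(4J+3)\cdot2Jk_j=k_{j+1}$ of them.\qed

\section{Termination of Solo Runs}\label{app:solo}
Let a process $p$ run alone from a reachable configuration, and let it first finish its current iteration.
After that, it abandons an iteration only if a swap returns something new.
This happens at most once per board object.
So $p$ posts after at most $z$ abandoned iterations.
From then on, every iteration is a post that runs the state created by the preceding one.
Thus $p$ extends a single thread, and every state in $K$ located after its starting point belongs to this thread.

The script has two kinds of unbounded loop.
The first is the loop of $\Narrow_{j+1}$.
In a stage that $p$ executes from its beginning, and that lies after the starting point, $p$ sees only one output.
So it leaves the loop.

The second is the loop of a long call.
Let $e\ge1$ be a phase that lies entirely after the starting point, and suppose that $p$ completes it.
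Then $p$ sees only its own plan $(\beta,\gamma)$, so its chain for phase $e+1$ consists of the single set $T=\{(\beta,\gamma)\}$.
All states in $K$ within the producer of phase $e$ belong to the thread.
Hence $\beta$ is disjoint from the thread's set $H_e$.
The values in $\beta$ were read by $p$ during the solo run.
For the rest of phase $e$, $p$ writes to this pool only inside $H_e$.
So the registers of $\beta$ are unchanged at $\head_{e+1}$.

If $p$ does not leave the long call there, it starts the first round of phase $e+1$.
The call of this round is idle, since the first call of a producer is the first call of a wait, and every $\Ser_j$ begins with an idle call.
So $v$ does not change, and $p$ writes only to the mailboxes of $\mathit{in}_v$, $a_v$ and $b_v$.
The mailbox $\bx(T,a_{1-v})$ is nonempty and disjoint from these, so it is not worn.
Hence $p$ commits.

Thus $p$ visits at most three iterations of any copy of an unbounded loop.
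The nesting depth of the script, the lengths of its other loops and the number of steps per post are bounded in terms of $n$.
So $p$ reaches the last instruction, and decides, within a number of steps bounded by a function of $n$.\qed

\end{document}
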